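\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{hyperref,cite,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\O}{\Omega}

\title{Sorting Without Balanced Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cost of sorting $n$ elements whose order is known to belong to an arbitrary given set of $N$ orderings, a set that need not have any balanced pair. Fredman proved in 1976 that $\log_2 N+2n$ comparisons suffice. We show that the worst such set requires
$$\log_2 N+n+\Theta\bigl(\min\bigl\{n,\sqrt{n\log N}\bigr\}\bigr)$$
comparisons whenever $n^3\le N\le n^{cn}$, for an absolute constant $c>0$. It follows that the number of comparisons needed to sort the pairwise sums $X+Y$ of two sets of $m$ numbers is $(1+o(1))m^2$, and we attain this bound in expectation by a randomized polynomial time algorithm. For average-case sorting from an arbitrary distribution, we show that the optimal coefficient of $n$ lies strictly between one and two.
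\end{abstract}

\section{Introduction}

If the order of $n$ elements is known to be one of $N$ possibilities, then identifying it takes at least $\log_2 N$ comparisons. The theory of balanced pairs arose from the question of how nearly this \emph{information bound} can be met. When some comparison always splits the remaining possibilities into two parts of similar size, the bound is correct to within a constant factor. This happens for the linear extensions of a partial order. Eppstein~\cite{Epp} conjectured that it also happens for the basic words of an antimatroid, and asked about still more general structures. He observed that arbitrary sets of orderings can be very unbalanced: for one permutation together with its $n-1$ adjacent transpositions, no comparison separates more than one ordering from the rest. Sorting this set takes $n-1$ comparisons, although its information bound is only $\log_2 n$.

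In this paper we ask how much the absence of balanced pairs can cost in total. A classical theorem of Fredman~\cite{Fre} says that it costs at most two comparisons per element, and the example above shows that it can cost one. We prove that the example is asymptotically the worst among all sets of $2^{o(n)}$ orderings, that it is not the worst among sets of exponential size, and that the transition is governed by a term of order $\sqrt{n\log N}$. The upper bound comes from a substitute for balanced pairs that is valid in every set of orderings. It closes the factor of two gap in the best known application of Fredman's theorem, the problem of sorting $X+Y$.

\section{Preliminaries}

\subsection{Sets of orderings}

A \emph{set of orderings} $\O$ is a nonempty collection of total orders on a common set of $n$ elements. A \emph{decision tree} for $\O$ compares pairs of elements in an unknown ordering $\sigma\in\O$ until only one member of $\O$ agrees with the outcomes. We assume that it never repeats a comparison. We write $C(\O)$ for the minimum depth of such a tree, and $C(n,N)$ for the maximum of $C(\O)$ over all sets of at most $N$ orderings of $n$ elements. Logarithms written $\log$ are binary, and $H(\mu)$ is the entropy in bits of a probability distribution~$\mu$.

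A \emph{link} of an ordering $\sigma$ is one of the $n-1$ pairs of elements that are consecutive in $\sigma$. We say that a comparison is \emph{wasted} for $\sigma$ if the compared pair is not a link of $\sigma$. The number of comparisons made on input $\sigma$ is at most $n-1$ plus the number of wasted ones. The following observation provides a converse.

\begin{lemma}
\label{lem:star}
Suppose that $\sigma\in\O$ has $r$ links, any one of which may be swapped to give another ordering in $\O$. Then, on input $\sigma$, every decision tree for $\O$ compares all $r$ of these links, in addition to its wasted comparisons.
\end{lemma}

\begin{proof}
The ordering obtained by swapping a link agrees with $\sigma$ on every other pair.
\end{proof}

\subsection{The information bound for partial orders and antimatroids}

Kahn and Saks~\cite{KS} proved that every finite partial order that is not total has a pair whose two orders each occur in at least $3/11$ of its linear extensions. Brightwell, Felsner and Trotter~\cite{BFT} improved the constant. The $\frac13$~--~$\frac23$ conjecture asserts that it can be raised to $1/3$. Computer-assisted proofs of this conjecture appeared in 2026; see Aguilera~\cite{Agu} and the work of Heilman and of Bai and Chan cited there. Each of these results implies that a partial order with $N$ linear extensions can be sorted with $O(\log N)$ comparisons. For width two, Linial~\cite{Lin} found the optimal constant in this bound. Berendsohn~\cite{Ber} showed that the information bound is also correct to within a constant factor for antimatroids, using a form of heapsort that does not look for balanced pairs.

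\subsection{The information bound for arbitrary sets of orderings}

Fredman~\cite{Fre} proved that
$$C(n,N)\le \log N+2n$$
by inserting the elements one at a time into a sorted list, using weighted binary searches. Moran and Yehudayoff~\cite{MY} proved the corresponding bound $H(\mu)+2n$ on the expected number of comparisons for an ordering drawn from a known distribution $\mu$. Lemma~\ref{lem:star} shows that the coefficient of $n$ in these bounds cannot be less than one. As far as we know, the gap between one and two has not previously been narrowed. Our main result is the following.

\begin{theorem}
\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $n$ and all $N$ with $n^3\le N\le n^{cn}$,
$$C(n,N)=\log N+n+\Theta\bigl(\min\bigl\{n,\sqrt{n\log N}\bigr\}\bigr).$$
The implied constants are absolute, and the upper bound holds for all $n$ and $N$.
\end{theorem}

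Fredman applied his bound to the $m^2$ sums $x_i+y_j$ of two sets of $m$ real numbers. These sums have only $m^{O(m)}$ possible orders, so they can be sorted with $(2+o(1))m^2$ comparisons. He also gave a quadratic lower bound. Lambert~\cite{Lam} and Steiger and Streinu~\cite{SS} later found polynomial time algorithms that use $O(m^2)$ comparisons. Far fewer queries suffice if one may also compare differences of sums~\cite{KLM}, but throughout this paper a query compares two of the elements being sorted.

\section{Weighted orderings}
\label{sec:weights}

Our algorithm assigns weights to the orderings, in the manner of the weighted majority algorithm of Littlestone and Warmuth~\cite{LW}. An ordering becomes heavier whenever a comparison is wasted for it. If the total weight never increases, then no ordering can accumulate much waste.

Fix a probability distribution $\mu$ that is positive on every ordering of $\O$, fix an integer $L\ge 3$, and set
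$$\delta=\frac1{8L+2}\le\frac1{26},\qquad \lambda=\frac1{1-\delta}=1+\frac1{8L+1}.$$
At any time, an ordering \emph{survives} if it agrees with all comparisons made so far. As in Fredman's algorithm, we maintain a set $S$ of elements that appear in the same order in all surviving orderings. We call $S$ the \emph{skeleton}. In each surviving ordering, $S$ cuts the other elements into $|S|+1$ contiguous \emph{gaps}, some of which may be empty. Different orderings may place different elements in the same gap.

For a surviving ordering $\sigma$, let $u(\sigma)$ be the number of comparisons made so far that are wasted for $\sigma$. Define its \emph{crowding} and its \emph{weight} to be
$$\psi(\sigma)=\sum_{G}\max\Bigl\{0,\frac{|G|}{L}-1\Bigr\},\qquad
w(\sigma)=\mu(\sigma)\,\lambda^{u(\sigma)+3\psi(\sigma)},$$
where the sum is over the gaps $G$ of $\sigma$. Adding an element to the skeleton splits one gap in two. This never increases $\psi(\sigma)$, and it decreases $\psi(\sigma)$ by at least one if both new gaps have at least $L$ elements.

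Let $W$ be the total weight of the surviving orderings. In this section, probabilities refer to a surviving ordering chosen with probability $w(\sigma)/W$, and $\Pr[x<y]$ is the probability that it places $x$ before $y$. A \emph{safe move} is a sequence of comparisons, possibly followed by an addition to the skeleton, such that:
\begin{enumerate}
\item each comparison has both outcomes possible at the time it is made;
\item whatever the outcomes, an ordering is eliminated or the skeleton grows; and
\item whatever the outcomes, $W$ is no larger after the move than before it.
\end{enumerate}
The next three subsections describe three sources of safe moves: \emph{weakly balanced pairs}, \emph{crowded gaps}, and \emph{cheap links}. We will see that one of them is present whenever more than one ordering survives.

\subsection{Weakly balanced pairs}

We say that $x,y$ is a \emph{weakly balanced pair} if $\delta\le\Pr[x<y]\le1-\delta$.

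\begin{lemma}
\label{lem:balanced}
Comparing a weakly balanced pair is a safe move.
\end{lemma}

\begin{proof}
The orderings that survive the comparison had total weight at most $(1-\delta)W$, and each of their weights is multiplied by at most $\lambda=1/(1-\delta)$.
\end{proof}

Write $x\prec y$ when $\Pr[y<x]<\delta$. The next lemma is a weighted form of~\cite[Lemma~2]{Epp}.

\begin{lemma}
\label{lem:total}
If there is no weakly balanced pair, then $\prec$ is a total order.
\end{lemma}

\begin{proof}
Every two elements are related in exactly one direction, so it suffices to exclude a cycle $x\prec y\prec z\prec x$. Each ordering violates one of these three relations, so such a cycle would give $1<3\delta$.
\end{proof}

We call this total order the \emph{majority ordering} and denote it by $\tau$. It need not belong to $\O$. However, it orders the skeleton in the same way as the surviving orderings do, so we may speak of its gaps.

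\subsection{Crowded gaps}

A gap of $\tau$ is \emph{crowded} if it has more than $4L$ elements.

\begin{lemma}
\label{lem:crowded}
If there is no weakly balanced pair and $\tau$ has a crowded gap, then there is a safe move.
\end{lemma}

\begin{proof}
Let $s\prec s'$ be the skeleton elements bounding the gap. If one of them is missing, replace it by a sentinel that precedes or follows every element. Choose an element $z$ of the gap, a set $A$ of $2L$ elements of the gap that precede $z$ in $\tau$, and a set $B$ of $2L$ elements of the gap that follow $z$ in $\tau$. Compare $z$ with $s$ and then with $s'$, omitting any comparison whose outcome is already determined.

If an outcome disagrees with $\tau$, end the move. The orderings that survive had total weight less than $\delta W$, so the new total weight is at most $\lambda^2\delta W<W$.

Otherwise, all surviving orderings place $z$ between $s$ and $s'$, and we add $z$ to the skeleton. We estimate the new weight using probabilities from before the move. Each $y\in A$ fails to satisfy $s<y<z$ with probability less than $2\delta$. By Markov's inequality, the probability that more than $L$ elements of $A$ fail is less than $4\delta$. The same holds for $B$ and the condition $z<y<s'$. Thus, with probability at least $1-8\delta$, the element $z$ splits its gap into two gaps of at least $L$ elements each. For such an ordering, $u$ increases by at most two and $\psi$ decreases by at least one, so its weight is multiplied by at most $\lambda^{-1}$. Every other weight is multiplied by at most $\lambda^2$. Hence $W$ is multiplied by at most
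$$(1-8\delta)\lambda^{-1}+8\delta\lambda^2=1-\delta+8\delta(\lambda^2-1+\delta).$$
This is at most one, because $\lambda^2-1+\delta\le(26/25)^2-1+1/26<1/8$.
\end{proof}

\subsection{Cheap links}

It remains to handle the case in which $\tau$ exists and has only short gaps. We would like to compare a link of $\tau$. The difficulty is that an ordering may agree with $\tau$ on the direction of nearly every link, while keeping almost none of them as links. For instance, interleaving the two halves of $\tau$ reverses only one link. A dense skeleton prevents this behavior.

\begin{lemma}
\label{lem:damage}
Suppose that $\tau$ has no crowded gap, and let $\sigma$ be a surviving ordering that reverses exactly $d$ links of $\tau$. Then at most $(8L+1)d$ links of $\tau$ fail to be links of $\sigma$.
\end{lemma}

\begin{proof}
Associate with each gap of $\tau$ the links along the path through that gap from one bounding skeleton element to the other. (For the first and last gaps, the path extends to the end of $\tau$.) Each link is associated with exactly one gap, and each gap has at most $4L+1$ links. Call a gap \emph{broken} if $\sigma$ reverses one of its links, and let $D$ be the set of elements in broken gaps. There are at most $d$ broken gaps, so they have at most $(4L+1)d$ links, and $|D|\le 4Ld$.

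After $D$ is deleted from $\tau$, any two consecutive elements either form a link of an unbroken gap or both belong to the skeleton. In either case $\sigma$ orders them as $\tau$ does. Therefore $\sigma$ and $\tau$ become equal when $D$ is deleted. It follows that a link of an unbroken gap fails to be a link of $\sigma$ only if $\sigma$ places an element of $D$ between its two ends. Each element of $D$ can lie between the ends of at most one such link. The total number of failures is at most $(4L+1)d+4Ld$.
\end{proof}

For a link $e$ of $\tau$, let $p_e$ be the probability that it is reversed, and let $q_e$ be the probability that its two elements are not consecutive. We say that $e$ is \emph{cheap} if $p_e>0$ and $q_e\le(8L+1)p_e$.

\begin{lemma}
\label{lem:cheap}
Comparing a cheap link is a safe move.
\end{lemma}

\begin{proof}
Both outcomes are possible, because $0<p_e<\delta$. If the outcome disagrees with $\tau$, the new total weight is at most $\lambda\delta W<W$. If it agrees, the new total weight is at most $\bigl(1-p_e+(\lambda-1)q_e\bigr)W\le W$.
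\end{proof}

\begin{theorem}
\label{thm:safe}
If more than one ordering survives, then there is a safe move.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:balanced}, \ref{lem:total} and~\ref{lem:crowded}, we may assume that $\tau$ exists and has no crowded gap. Taking expectations in Lemma~\ref{lem:damage} gives
$$\sum_e q_e\le(8L+1)\sum_e p_e.$$
Some surviving ordering differs from $\tau$ and therefore reverses one of its links, so the right hand side is positive. The inequality remains true when both sums are restricted to the links with $p_e>0$. One of these links is therefore cheap, and Lemma~\ref{lem:cheap} applies.
\end{proof}

\section{Sets of orderings in general}

\subsection{The upper bound}

Let $P(\O)$ be the partial order formed by the relations common to all orderings of $\O$, and let $h$ be the number of elements in its longest chain. For $\sigma\in\O$, let $j(\sigma)$ be the number of links of $\sigma$ whose elements are incomparable in $P(\O)$. Both $j(\sigma)$ and $n-h$ are at most $n-1$.

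\begin{theorem}
\label{thm:pointwise}
For every set of orderings $\O$, every positive probability distribution $\mu$ on $\O$, and every integer $L\ge3$, there is a decision tree for $\O$ that makes at most
$$j(\sigma)+\frac{3(n-h)}{L}+(8L+2)\ln\frac1{\mu(\sigma)}$$
comparisons on each input $\sigma\in\O$.
\end{theorem}

\begin{proof}
Take a longest chain of $P(\O)$ as the initial skeleton. Every ordering then has crowding at most $(n-h)/L$, so initially $W\le\lambda^{3(n-h)/L}$. By Theorem~\ref{thm:safe}, we may make safe moves until only the input $\sigma$ survives. This takes finitely many moves, as each one eliminates an ordering or enlarges the skeleton. At the end,
$$\mu(\sigma)\lambda^{u(\sigma)}\le W\le\lambda^{3(n-h)/L}.$$
Because $\ln\lambda\ge\delta$, we obtain $u(\sigma)\le 3(n-h)/L+(8L+2)\ln(1/\mu(\sigma))$. The compared pairs are distinct and incomparable in $P(\O)$, so at most $j(\sigma)$ comparisons are not wasted.
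\end{proof}

\begin{corollary}
\label{cor:upper}
Let $|\O|\le N$, and let $J$ be an upper bound on $n-h$ and on all of the numbers $j(\sigma)$; for instance, $J=n-1$. Then
$$C(\O)\le J+10\sqrt{J\ln N}+26\ln N.$$
\end{corollary}

\begin{proof}
We may assume that $|\O|\ge2$. Apply Theorem~\ref{thm:pointwise} to the uniform distribution, with $L=\max\{3,\lceil a\rceil\}$ for $a=\sqrt{3J/(8\ln N)}$. Then $a\le L\le a+3$, and the bound is at most $J+2\sqrt{24J\ln N}+26\ln N$.
\end{proof}

Averaging the bound of Theorem~\ref{thm:pointwise} before choosing $L$ shows in the same way that an ordering drawn from any distribution $\mu$ can be sorted with $n+O\bigl(\sqrt{nH(\mu)}+H(\mu)\bigr)$ comparisons in expectation.

\subsection{The lower bound}

The square root in Corollary~\ref{cor:upper} reflects a real dilemma. An algorithm that makes many comparisons between distant elements wastes them. An algorithm that makes few such comparisons leaves long blocks of elements free to move, and these blocks can be used to separate the links that it has already compared.

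\begin{lemma}
\label{lem:lower}
For all integers $k\ge1$ and $n\ge10^5k$, there is a set $\O$ of at most $3n^2100^k$ orderings of $n$ elements with
$$C(\O)\ge n-1+\frac{\sqrt{nk}}{20}.$$
\end{lemma}

\begin{proof}
Let $\iota$ be the natural ordering of $\{1,\dots,n\}$, and set $\ell=\lceil\sqrt{n/k}\,\rceil$ and $m=\lfloor n/\ell\rfloor-1$. The assumption on $n$ gives $317\le\ell\le\sqrt n+1$ and $m\ge0.98\sqrt{nk}>300k$. For each \emph{offset} $a\in\{0,\dots,\ell-1\}$, define $m$ \emph{blocks}
$$\{a+i\ell+1,\dots,a+(i+1)\ell\},\qquad 0\le i<m.$$
Fewer than $2\ell$ elements lie outside these blocks.

A \emph{pattern} is a sequence $(f_1,r_1,\dots,f_k,r_k)$ of distinct block indices. It \emph{fits} a pair $(F,R)$ of sets of indices if every $f_i$ belongs to $F$ and every $r_i$ belongs to $R$. Suppose that $|F|\ge m/2$ and $|R|\ge m/20$. Because $2k<m/40$, a sequence of $2k$ independent uniformly random indices is a pattern fitting $(F,R)$ with probability at least
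$$\Bigl(\frac12-\frac1{40}\Bigr)^k\Bigl(\frac1{20}-\frac1{40}\Bigr)^k>100^{-k}.$$
Among $2m\cdot100^k$ independent sequences, the probability that none fits $(F,R)$ is at most $e^{-2m}$. There are at most $4^m<e^{2m}$ pairs $(F,R)$. We may therefore fix a list of at most $2m\cdot100^k$ patterns that contains a pattern fitting each such pair.

From an offset and a pattern we derive an ordering, as follows. Start with $\iota$. For each $i$, remove block $f_i$ and interleave it with block $r_i$, alternating between the two blocks and keeping each of them in increasing order. Let $\O$ consist of $\iota$, the orderings derived from all offsets and all patterns on the list, and every ordering obtained from one of these by swapping a link. Then
$$|\O|\le n\bigl(1+2\ell m\cdot100^k\bigr)\le3n^2100^k.$$
Fix a decision tree for $\O$. By Lemma~\ref{lem:star}, it suffices to show that the tree wastes at least $\sqrt{nk}/20$ comparisons on $\iota$ or on one of the derived orderings.

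On input $\iota$ the tree makes at least $n-1$ comparisons. Consider only the first $\lfloor n/8\rfloor$ of them. If at least $m/16$ of these are wasted for $\iota$, we are done, so suppose not. Choose the offset $a$ so that at most $n/(8\ell)$ of the compared pairs have the form $\{x,x+1\}$ with $x\equiv a\pmod\ell$.

Call a block \emph{free} if no compared pair has exactly one element in it. The number of blocks that are not free is at most
$$2\Bigl(\frac n{8\ell}+\frac m{16}\Bigr)\le\frac{m+2}4+\frac m8\le\frac m2.$$
Call a block \emph{rich} if it contains at least $\ell/20$ compared links of $\iota$. The number of compared links that lie within blocks is at least
$$\frac n8-1-\frac m{16}-\frac n{8\ell}-2\ell\ge\frac n{10}.$$
At most $n/20$ of these lie in blocks that are not rich, so there are at least $n/(20\ell)\ge m/20$ rich blocks.

Our list therefore contains a pattern in which each block $f_i$ is free and each block $r_i$ is rich. Let $\sigma$ be the ordering derived from it. Only free blocks have been moved, and their internal orders have been preserved, so $\sigma$ agrees with $\iota$ on all of the comparisons under consideration. The tree thus makes these same comparisons on input $\sigma$. But no pair within a block $r_i$ is a link of $\sigma$. Hence at least $k\ell/20\ge\sqrt{nk}/20$ comparisons are wasted for $\sigma$.
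\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound follows from Corollary~\ref{cor:upper} when $\log N\le n$, and from Fredman's bound otherwise. For the lower bound we take $c=10^{-6}$ and assume that $n$ is large.

Suppose first that $n^3\le N\le2^{n/10^5}$, and let $k=\lfloor\log_{100}(N/(3n^2))\rfloor$. Since $N/n^2\ge N^{1/3}$, we have $(\log N)/25\le k\le n/10^5$. We also have $\log N\le\sqrt{n\log N}/316$. Lemma~\ref{lem:lower} now gives
\begin{equation}
\label{eq:small}
C(n,N)\ge n-1+\frac{\sqrt{n\log N}}{100}\ge\log N+n+\frac{\sqrt{n\log N}}{200}.
\end{equation}

Suppose instead that $2^{n/10^5}<N\le n^{cn}$. Set $r=\lfloor n/10^5\rfloor$, $n'=n-r$, and $N_0=\lfloor2^{n'/10^5}\rfloor$. By~\eqref{eq:small}, there is a set $\O_0$ of at most $N_0$ orderings of $n'$ elements with
$$C(\O_0)\ge\log N_0+n'+\frac{n'}{70000}.$$
Because $r!\ge N$, we may choose a set $\O_1$ of exactly $\lfloor N/N_0\rfloor$ orderings of the other $r$ elements. Let $\O$ consist of all concatenations of an ordering in $\O_0$ with an ordering in $\O_1$. A comparison gives information about at most one of the two parts, and an adversary can answer it so that the number of comparisons still needed for that part falls by at most one. Therefore
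$$C(\O)\ge C(\O_0)+C(\O_1)\ge C(\O_0)+\log\frac N{2N_0}\ge\log N+n+\frac{4n}{10^6}-1,$$
as required.
\end{proof}

\subsection{The average case}

Let $A(\mu)$ be the minimum expected number of comparisons needed to identify an ordering drawn from $\mu$. Here we can improve the coefficient two with no restriction on the entropy.

We use two facts from coding theory. The first is Gallager's bound~\cite{Gal} on the amount by which the expected length of a Huffman code exceeds the entropy. If the largest probability is $p$, this amount is at most $p+0.087$ when $p<\frac12$, and at most $2-H(p,1-p)-p$ when $p\ge\frac12$. It is thus always at most one. By convexity of the second expression, it is at most $\frac34$ when $p\le\frac{15}{16}$. The second fact is that any prefix code for an ordered set can be replaced by an order-preserving code in which each word is at most one bit longer~\cite{GM}. An order-preserving code for the gaps of a skeleton describes a binary search among them.

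\begin{theorem}
\label{thm:average}
Every distribution $\mu$ on the orderings of $n$ elements satisfies $A(\mu)\le H(\mu)+\frac{15}8n$. There are distributions with $A(\mu)\ge H(\mu)+1.003n-O(1)$.
\end{theorem}

\begin{proof}
For the upper bound, we grow a skeleton from a single element, in a sequence of steps. Probabilities now refer to $\mu$ conditioned on the outcomes of the previous steps. Define the \emph{excess} of a step to be its expected number of comparisons minus the entropy of its sequence of outcomes. By the chain rule for entropy, the expected cost of the algorithm is $H(\mu)$ plus the expected sum of the excesses. By the facts above, any element can be inserted into the skeleton with excess at most two. The excess is at most $\frac74$ unless the element belongs to one particular gap with probability greater than $\frac{15}{16}$.

Suppose that $|S|<(n-1)/2$, so that there are more elements outside the skeleton than there are gaps. If some element can be inserted with excess at most $\frac74$, insert it. Otherwise, there are two elements that each belong to the same gap with probability greater than $\frac{15}{16}$. Compare them with each other. Then compare the smaller with the lower end of the gap and the larger with the upper end, where these ends exist. With probability at least $\frac78$ this places both elements. In the remaining case, insert them one at a time. The expected total excess is at most $3+4/8$, which is again $\frac74$ per element.

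At least $(n-3)/2$ elements are inserted in these two ways, and we insert the rest with excess at most two each. The total is at most $2(n-1)-(n-3)/8<\frac{15}8n$.

For the lower bound, consider first a block of $189$ elements $1,\dots,189$. For $63\le i\le125$, define the \emph{fold} at $i$ by replacing the segment $i-62,\dots,i+63$ of the natural ordering by
$$i+1,\ i-62,\ i+2,\ i-61,\ \dots,\ i+63,\ i.$$
Call the $63$ pairs $\{i,i+1\}$ with $63\le i\le125$ \emph{central}. The fold at $i$ reverses no link of the natural ordering other than $\{i,i+1\}$, and it separates every other central pair. Give probability $31/32$ to the natural ordering, and divide the remaining probability equally among the folds. This distribution has entropy less than $0.39$.

If a decision tree wastes a comparison on the natural ordering, then its expected waste is at least $31/32$. Otherwise it compares only links on this input, and it must compare all central pairs. On the fold at the $t$th central pair that it compares, it wastes at least $t-1$ comparisons. Its expected waste is then at least $\frac1{32}\cdot\frac{62}2$, which is again $31/32$.

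Now concatenate $\lfloor n/189\rfloor$ independent blocks, followed by any leftover elements in a fixed order. Conditioning on all blocks but one shows that each block contributes at least $31/32$ to the expected waste. Finally, mix this distribution with a sufficiently small multiple of the uniform distribution on all $n!$ orderings. This changes the entropy and the bound on the expected waste by at most one, and by Lemma~\ref{lem:star} it forces all $n-1$ links of the input to be compared. The resulting distribution has
$$A(\mu)-H(\mu)\ge n+\Bigl(\frac{31}{32}-0.39\Bigr)\frac n{189}-O(1)\ge1.003n-O(1).\qedhere$$
\end{proof}

The upper bound applies to all positive distributions on a fixed set $\O$, and by continuity to their limits. The minimax theorem therefore gives, for every set of $N$ orderings, a randomized decision tree that makes at most $\log N+\frac{15}8n$ comparisons in expectation on every input.

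\section{Sets of orderings in particular}

We now turn to sets of orderings that come from geometry and from partial orders. When the elements are real numbers, a comparison may report equality, and we order equal numbers by their indices. In particular, $n$ linear functions $f_1,\dots,f_n$ on $\mathbb{R}^d$ define a set of orderings, by sorting their values at each point. The ordering at a point is determined by the signs of the $M=\binom n2$ differences $f_i-f_j$. An arrangement of $M$ hyperplanes in $\mathbb{R}^d$ has at most $\sum_{i\le d}2^i\binom Mi\le(2M+1)^d$ faces, so there are at most $n^{2d}$ orderings.

\subsection{Pairwise sums}

The new part of the following theorem is the upper bound. The lower bound goes back to Fredman~\cite{Fre}, and we include a proof in order to exhibit the constant.

\begin{theorem}
\label{thm:xy}
The worst-case number of comparisons needed to sort the $m^2$ sums $x_i+y_j$ of real numbers $x_1,\dots,x_m$ and $y_1,\dots,y_m$ is at least $(m-1)^2$ and at most $m^2+O(m^{3/2}\sqrt{\log m})$.
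\end{theorem}

\begin{proof}
The sums are $n=m^2$ linear functions on $\mathbb{R}^{2m}$, so $\log N=O(m\log m)$, and the upper bound follows from Corollary~\ref{cor:upper}.

For the lower bound, take $x_i=10mi$ and $y_j=(10m+3)j$. The resulting ordering $\sigma$ sorts the pairs $(i,j)$ first by the diagonal $i+j$ and then by $j$. Given $1\le a,b<m$, add two to each $x_i$ with $i>a$ and subtract two from each $y_j$ with $j>b$. No sum changes by more than two, so the diagonals remain separated. The step from $(i+1,j)$ to $(i,j+1)$ along a diagonal now increases the sum by $3$ if $i\ne a$ and $j\ne b$, by $-1$ if $i=a$ and $j=b$, and by $1$ otherwise. On the diagonal containing the step of size $-1$, all other steps have size $3$. Thus the only change to $\sigma$ is the swap of the link formed by $(a+1,b)$ and $(a,b+1)$. There are $(m-1)^2$ such links, and Lemma~\ref{lem:star} applies.
\end{proof}

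\subsection{Linear functions in polynomial time}

The algorithm of Section~\ref{sec:weights} keeps a weight for every ordering, and for $X+Y$ this takes exponential time. For linear functions, we can replace the weights by random sampling. The analysis uses the standard technique of backwards analysis for small bases of optimization problems~\cite{Cla,GW}.

Let $x\in\mathbb{R}^d$ be the unknown point, and suppose that the functions $f_i$ have rational coefficients. For a set $K$ of pairs of indices, define the \emph{guess} $g(K)$ to be the point $y$ of minimum Euclidean norm such that, for each $(i,j)\in K$, the difference $f_i(y)-f_j(y)$ is at least $1$, equal to $0$, or at most $-1$, according to the sign of $f_i(x)-f_j(x)$. A large multiple of $x$ satisfies these constraints, so the guess exists and is unique. Given the signs, it can be computed in polynomial time by convex quadratic programming~\cite{KTK}.

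\begin{lemma}
\label{lem:basis}
Every set $K$ of pairs has a subset $K_0$ of at most $d$ pairs such that $g(K')=g(K)$ whenever $K_0\subseteq K'\subseteq K$.
\end{lemma}

\begin{proof}
Write each equality as two inequalities. The optimality condition for $g(K)$ states that it is a nonnegative combination of the inward normals of the tight constraints. By Carath\'eodory's theorem for cones, at most $d$ of these normals are needed. Let $K_0$ consist of the corresponding pairs. The same combination then certifies optimality for $K'$.
\end{proof}

\begin{theorem}
\label{thm:linear}
There is a randomized polynomial time algorithm that is given $n$ linear functions on $\mathbb{R}^d$ with rational coefficients, always sorts their values at an unknown point correctly, and makes $n+O(\sqrt{dn}\,\log^2n)$ comparisons in expectation. In particular, it sorts $X+Y$ with $m^2+O(m^{3/2}\log^2m)$ comparisons in expectation.
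\end{theorem}

\begin{proof}
Let $t=\lceil\sqrt{dn}\,\log n\rceil$. If $t\ge n$, use mergesort. Otherwise choose a uniformly random skeleton $S$ of $t$ elements, and mergesort it. Sorting a set reveals the signs of all of its pairs, because all of its links are compared. Compute the guess for the pairs within $S$, and assign each other element to the gap of $S$ that it occupies at this guess. Call the element \emph{stray} if this is not its true gap. For each of the $t+1$ gaps, form a \emph{cell} consisting of the elements assigned to the gap and the skeleton elements that bound it.

Process the cells in a uniformly random order. For each cell, compute the guess for all pairs that lie within a previously processed cell. Order the new cell according to this guess, and compare its consecutive elements. If every outcome has the predicted sign, then the cell is sorted. Otherwise we say that the cell \emph{fails}, and we mergesort it. Once all cells are sorted, the strays are known, as is the order of all other elements. Finish by inserting the strays using binary search.

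Checking the consecutive elements of all cells takes $(n-t)+2t-(t+1)=n-1$ comparisons. It remains to bound the other costs.

If $z$ is stray, then adding $z$ to $S$ changes the guess. We may generate $S$ and a random element $z\notin S$ by choosing a random set of $t+1$ elements and removing one of them at random. By Lemma~\ref{lem:basis}, at most $2d$ of the possible removals change the guess. The expected number of strays is therefore at most $2dn/(t+1)$.

Similarly, if the $i$th cell fails, then adding its pairs changes the guess. Condition on $S$ and on the unordered set of the first $i$ cells. By Lemma~\ref{lem:basis}, there are at most $d$ cells in this set whose removal changes the guess, so the $i$th cell fails with probability at most $d/i$. For each choice of $S$, the expected number of failures is thus $O(d\log n)$.

Apart from strays, a cell has at most $\Gamma+2$ elements, where $\Gamma$ is the size of the largest true gap. The probability that $\Gamma\ge b$ is at most $ne^{-bt/n}$, so $\Gamma$ has expectation $O((n/t)\log n)$. Hence the expected total size of the failed cells is $O((dn/t)\log^2n)$. Sorting $S$, sorting the failed cells, and inserting the strays together take
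$$O\Bigl(t\log n+\frac{dn}t\log^3n\Bigr)=O\bigl(\sqrt{dn}\,\log^2n\bigr)$$
comparisons in expectation.
\end{proof}

\subsection{Sets of linear extensions}

When the orderings are all known to extend a partial order $P$, the number of elements can be replaced by a smaller parameter. Let $J(P)$ be the maximum, over all linear extensions of $P$, of the number of links formed by incomparable elements.

\begin{theorem}
\label{thm:poset}
Let $P$ be a finite partial order, let $J=J(P)$, and let $N>J$. Then the maximum of $C(\O)$ over all sets $\O$ of at most $N$ linear extensions of $P$ lies between $J$ and $J+10\sqrt{J\ln N}+26\ln N$. In particular, it is $(1+o(1))J$ when $\log N=o(J)$.
\end{theorem}

\begin{proof}
For the lower bound, apply Lemma~\ref{lem:star} to a linear extension with $J$ incomparable links, together with the $J$ extensions obtained by swapping them.

For the upper bound, suppose that the longest chain of $P$ has $h_0$ elements. Repeatedly removing all minimal elements partitions $P$ into $h_0$ antichains. Listing these in order gives a linear extension with at least $n-h_0$ incomparable links, so $n-h_0\le J$. The partial order $P(\O)$ contains $P$, so $n-h\le J$, and $j(\sigma)\le J$ for every $\sigma\in\O$. Corollary~\ref{cor:upper} completes the proof.
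\end{proof}

\section{Conclusions}

An arbitrary set of orderings need not have a balanced pair, but it always has a weakly balanced pair, a crowded gap, or a cheap link. These are enough to sort any set of $2^{o(n)}$ orderings with only $o(n)$ comparisons beyond the $n-1$ that may be needed to check the answer. We have determined the order of this extra term, and with it the leading term in the comparison complexity of sorting $X+Y$.

We have not determined the optimal coefficient of $n$ for sets of exponential size. Our results place it between $1.003$ and $15/8$ in the average case. In the deterministic worst case they show only that it exceeds one, and we do not know whether Fredman's coefficient two can be lowered for all $N$. Nor do they address Eppstein's conjecture itself, or improve the constant factor in the $O(\log N)$ bounds for partial orders and antimatroids. It would be interesting to know whether Linial's optimal bound for width two, the logarithm of $N$ to the base $(1+\sqrt5)/2$, holds for all of these structures.

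\raggedright
\end{document}
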